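\documentclass[notitlepage,leqno,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.54cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{df}[lem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\D}{\Delta}
\newcommand{\e}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fm}{\mathfrak{m}}

\title{\bf Non-compactness for the resonant constant $Q$-curvature problem in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

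\begin{center}{\bf Abstract}\end{center}
On a closed four-manifold whose Paneitz operator has trivial kernel, the conformal metrics of constant $Q$-curvature and unit volume form a compact set, provided that the total $Q$-curvature is not a positive integer multiple of that of the round sphere. At these resonant values, compactness is known under a non-degeneracy assumption. We prove that it is false in general. For every $m\geq 1$, we construct a smooth closed Riemannian four-manifold, different from the sphere and with non-negative Paneitz operator of trivial kernel, on which a sequence of conformal metrics of constant $Q$-curvature blows up at $m$ points. We also show that the bubbling rate at resonance can have arbitrarily high finite order and either sign.

\bigskip
\centerline{\bf AMS subject classification: 53C21, 35B44, 35J30, 58J05.}

\section{Introduction and statement of the results}

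A basic question about a curvature equation in conformal geometry is whether its solutions in a given conformal class form a compact set. For the Gauss curvature of a closed surface the answer is classical. The conformal metric of constant curvature and unit area is unique, except on the sphere, where the M\"obius group produces a non-compact family.

On a closed connected four-manifold $(M,g)$, the roles of the Laplacian and of the Gauss curvature are taken by the Paneitz operator and by Branson's $Q$-curvature:
$$
\langle P_gu,v\rangle=\int_M\Big(\D_gu\,\D_gv+\big(\tfrac23R_gg-2Ric_g\big)(\nabla u,\nabla v)\Big)dV_g,\qquad
Q_g=\tfrac16\big(-\D_gR_g+R_g^2-3|Ric_g|^2\big).
$$
Here $Q_g$ is the quantity $Q^4_g$ of \cite{nd}, which is twice the one used in \cite{an,mal}. For $g_u=e^{2u}g$ one has $P_{g_u}=e^{-4u}P_g$ and $P_gu+Q_g=Q_{g_u}e^{4u}$. The number $\kappa_g=\int_MQ_gdV_g$ is a conformal invariant, equal to $16\pi^2$ for the round sphere, and the Chern-Gauss-Bonnet formula reads
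\begin{equation}\label{cgb}
\kappa_g+\frac14\int_M|W_g|^2dV_g=8\pi^2\chi(M).
\end{equation}
When $\kappa_g>0$, the conformal metrics of constant $Q$-curvature are given, up to scaling, by the solutions of
\begin{equation}\label{main}
P_gu+Q_g=6e^{4u}\quad\text{in }M.
\end{equation}
We call $P_g$ \emph{positive} if $P_g\geq0$ and $\ker P_g=\R$.

Chang and Yang \cite{cy} found a conformal metric of constant $Q$-curvature when $P_g$ is positive and $\kappa_g<16\pi^2$. Djadli and Malchiodi \cite{dm} did so whenever $\ker P_g=\R$ and $\kappa_g\notin16\pi^2\N^*$. Under the latter assumptions, Malchiodi \cite{mal} and Druet and Robert \cite{dr} proved that the set of such metrics with unit volume is compact.

The remaining case $\kappa_g=16\pi^2m$, $m\in\N^*$, is called \emph{resonant}. It was studied by Li, Li and Liu \cite{lll}, Weinstein and Zhang \cite{wz}, Ndiaye \cite{nd}, and Ahmedou and Ndiaye \cite{an}. For blowing-up solutions of
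\begin{equation}\label{teq}
P_gu_l+t_lQ_g=t_l\kappa_ge^{4u_l},\qquad t_l\to1,
\end{equation}
Ndiaye \cite{nd} obtained the bubbling rate formula
\begin{equation}\label{rate}
t_l-1=c\,e^{-2\max_Mu_l}\big(\cL_K(A)+o(1)\big),\qquad c>0.
\end{equation}
Here $K\equiv1$, the configuration $A$ of blow-up points is a critical point of an interaction function built from the Green's function of $P_g$, and $\cL_K(A)$ is a kind of mass. Compactness for \eqref{main} follows under the assumption $(ND)_0$ that the mass is non-zero at every critical configuration, and this a priori bound is what defines the resonant Leray-Schauder degree in \cite{nd,an}. It is natural to ask whether, away from the round sphere, $(ND)_0$ can be dropped. To our knowledge, the round sphere was the only known example with $\ker P_g=\R$ for which compactness fails.

We show that the answer is negative at every resonant value.

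\begin{thm}\label{t1}
Let $(N,g_N)$ be a closed connected four-manifold with positive Paneitz operator and $\kappa_{g_N}>16\pi^2$, and let $m\in\N^*$. Then a connected sum $M$ of finitely many copies of $N$ carries a $C^\infty$ metric $g$ with the following properties.
\begin{itemize}
\item[(i)] $P_g$ is positive and $\kappa_g=16\pi^2m$.
\item[(ii)] There are smooth solutions $u_l$ of \eqref{main} and distinct points $a_1,\dots,a_m\in M$ such that
$$\max_Mu_l\to+\infty,\qquad 6e^{4u_l}dV_g\rightharpoonup16\pi^2\sum_{i=1}^m\delta_{a_i}.$$
\item[(iii)] $M$ is not a sphere, and the metrics $e^{2u_l}g$ have unbounded curvature, so that they are non-compact even modulo diffeomorphisms.
\end{itemize}
\end{thm}

Such manifolds $N$ exist: a product of two surfaces is given in Lemma \ref{block}. Theorem \ref{t1} shows that the compactness theorem of Malchiodi and Druet-Robert is optimal.

\begin{cor}\label{c1}
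For $\kappa\in\R$ the following are equivalent.
\begin{itemize}
\item[(a)] On every closed connected four-manifold $(M,g)$ with $\ker P_g=\R$ and $\kappa_g=\kappa$, not conformal to the round sphere, the conformal metrics of constant $Q$-curvature and unit volume form a $C^\infty$-compact set.
\item[(b)] $\kappa\notin16\pi^2\N^*$.
\end{itemize}
\end{cor}

Our second theorem shows that the first non-zero term in \eqref{rate} can occur at arbitrarily high order.

\begin{thm}\label{t2}
Let $m\in\N^*$, let $k\geq2$ with $k\neq3$, and choose a sign. The manifold $M$ of Theorem \ref{t1} carries a smooth metric $g$, with $P_g$ positive and $\kappa_g=16\pi^2m$, for which \eqref{teq} has blowing-up solutions such that $(t_l-1)e^{2k\max_Mu_l}$ converges to a non-zero limit of the chosen sign.
\end{thm}

For comparison, compactness holds for the Yamabe equation off the round sphere up to dimension $24$ \cite{kms}, and fails from dimension $25$ on \cite{br,brm}. For the $Q$-curvature equation in dimensions $n\geq5$ the same threshold appears under suitable positivity assumptions \cite{wzh,gkw1}; see \cite{gkw2} for higher orders. For the singular Liouville equation on tori, non-compact families at a resonant parameter were found by Lin and Wang \cite{lw}. By a theorem of Gursky \cite{gu}, our examples necessarily have negative Yamabe invariant. We do not treat the resonant problem in even dimensions $n\geq6$.

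\medskip
We now describe the proof. The examples in \cite{br,brm,wzh,gkw2} are perturbations of the round sphere, which already has a non-compact family of solutions. This starting point is not available here, because by \eqref{cgb} every resonant metric on $\Sp^4$ is conformally flat. Instead we build, on a manifold which is not a sphere, a family of bubbles of size $\sqrt s$ which solves \eqref{main} to every order in $s$. The first order is arranged by a global construction (Section \ref{s4}). At each higher order there are finitely many obstructions. We prove that small changes of the metric near the blow-up points can move them in every direction, apart from one obstruction at order three, which vanishes identically (Sections \ref{s3} and \ref{s5}). In the presence of a finite symmetry, \eqref{main} reduces to one scalar equation $\tau_g(s)=0$ (Section \ref{s6}), and we choose $g$ so that $\tau_g$ changes sign infinitely often as $s\to0$.

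The idea of superposing perturbations of the metric at shrinking scales, which act through their second variation, comes from the work of Ambrosetti-Malchiodi \cite{am}, Berti-Malchiodi \cite{bm} and Brendle \cite{br}. The fast oscillations of Section \ref{s4} are in the spirit of Nash \cite{nash}. Positivity of Paneitz operators on connected sums was studied by Xu and Yang \cite{xy}.

\section{Notations and preliminaries}\label{s2}

We work in the following setting, which is realized in Section \ref{s4}. A finite group $\Gamma$ acts on $M$, and the orbit $\cO$ of a point $a$ has $m$ elements. On a ball $B$ centered at $a$ there are coordinates $x$ in which the stabilizer of $a$ acts as $\{\pm\mathrm{Id}\}$, and the $m$ translates of $B$ are disjoint. \emph{All functions, tensors and measures on $M$ are $\Gamma$-invariant, and those on $\R^4$ are even.} Objects defined on $B$ are carried to its translates by $\Gamma$.

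We write $\rho=|x|$, $g_e=|dx|^2$ and $M^*=M\setminus\cO$. We fix a radial function $\chi\in C_c^\infty(B)$, with $0\le\chi\le1$ and $\chi=1$ near $a$, and a smooth function $\zeta\geq0$, $\zeta\not\equiv0$, which vanishes on $B$. A smooth metric $g$ is \emph{admissible} if $P_g$ is positive and $g=g_e$ in some neighborhood of $a$. Recall that $\D^2\log\rho=-8\pi^2\delta_0$. We set
\begin{equation}\label{defN}
U_s=-\chi\log(s+\rho^2),\qquad \cN(g,w)=P_g(U_s+w)+Q_g-96s^2e^{4(U_s+w)}.
\end{equation}
If $s>0$ and $\cN(g,w)=0$, then $U_s+w+\log(2\sqrt s)$ solves \eqref{main}. Where $g=g_e$ and $\chi=1$ we have $\D^2U_s=V$, and
\begin{equation}\label{local}
\cN(g,w)=\cL w-V(e^{4w}-1-4w),\qquad V=\frac{96s^2}{(s+\rho^2)^4},\qquad \cL=\D^2-4V.
\end{equation}

For $\beta\in\R$, let $C^l_\beta$ be the weighted H\"older space on $\R^4\setminus\{0\}$ with norm $\sup_{r>0}r^{-\beta}\|v(r\,\cdot)\|_{C^{l,1/2}(\{1\leq\rho\leq2\})}$. On $M^*$ we use the same notation, with the weighted norm near $\cO$ and the ordinary norm elsewhere. On spherical harmonics of degree $\ell$, the indicial roots of $\D^2$ are $\pm\ell$ and $\pm(\ell+2)$. For even functions these are even integers. The standard theory of weighted spaces \cite{mp,lm} therefore gives the following.

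\begin{lem}\label{weight}
On $\R^4\setminus\{0\}$, the map $\D^2:C^4_\beta\to C^0_{\beta-4}$ is an isomorphism for every odd integer $\beta$. Let $d\geq0$ be even, and let $f\in C^0_{d-5}\cap C^0_{d-3}$ be orthogonal to $\rho^{-d}Y$ for all spherical harmonics $Y$ of degree $d$ or $d-2$. Then the solutions of $\D^2v=f$ in $C^4_{d-1}$ and in $C^4_{d+1}$ coincide if $d>0$, and differ by a constant if $d=0$.
\end{lem}

It follows that, for admissible $g$,
\begin{equation}\label{onto}
P_g:C^4_{-1}(M^*)\to C^0_{-5}(M^*)\quad\text{is onto}.
\end{equation}
Indeed, Lemma \ref{weight} and a cut-off reduce us to data vanishing near $\cO$. We make their integral zero using a cut-off of a multiple of $\log\rho$, and then solve on $M$.

On $M^*$ we can expand \eqref{defN} in powers of $s$. We write $[s^j]$ for the coefficient of $s^j$. Computing modulo $s^{k+1}$, we define the Banach spaces
$$
\cX^k_\beta=\Big\{\sum_{j=0}^ks^jw_j:\ w_j\in C^4_{\beta-2j}(M^*)\Big\},\qquad
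\cY^k_\beta=\Big\{\sum_{j=0}^ks^jf_j:\ f_j\in C^0_{\beta-4-2j}(M^*)\Big\}.
$$
Thus $s$ counts as $\rho^2$. Weights add under multiplication, and $s^2e^{4U_s}\in\cY^k_0$. By \eqref{local}, if $g$ is admissible and $\beta>0$, then $\cN(g,\cdot):\cX^k_\beta\to\cY^k_\beta$ is smooth. Adding a constant multiple of $s^k$ to $w$ does not change $\cN(g,w)$ modulo $s^{k+1}$. We let $\mathcal T=\R s+\R s^3$, also taken modulo $s^{k+1}$.

\begin{df}
Let $k\geq1$ and $c\in\R$. A \emph{formal solution of order $k$ with defect $c$} is a pair $(g,w)$, with $g$ admissible and $w\in\cX^k_{2k+1}$, such that $\cN(g,w)=cs^k\zeta$ modulo $s^{k+1}$. It is \emph{regular} if there is a finite-dimensional space $\mathcal H$ of smooth symmetric tensors vanishing near $\cO$ such that the map
$$
\mathcal H\times\cX^k_{2k+1}\times\mathcal T\to\cY^k_{2k+1},\qquad(h,v,\sigma)\mapsto D\cN(g,w)(h,v)-\sigma\zeta
$$
is onto.
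\end{df}

Integrating the coefficient of $s^0$ shows that $\kappa_g=16\pi^2m$ for every formal solution. The parameter $\sigma$ is allowed because of the following two identities.

\begin{lem}\label{ident}
Let $g$ be admissible, $k\geq1$, $w\in\cX^k_{2k+1}$, and $\cN(g,w)=\sum_{j\leq k}\tau_js^j\zeta$ with $\tau_j\in\R$. Then $\tau_1=0$. If $k\geq3$ and $\tau_2=0$, then also $\tau_3=0$.
\end{lem}
\begin{proof}
Write $U_s+w=\sum s^ju_j$. Near $a$ we have $u_j=\frac{(-1)^j}{j}\rho^{-2j}+w_j$ for $j\geq1$. Integrate $P_gu_1=\tau_1\zeta$ over the complement of the balls $\{\rho<\e\}$. Since $w_1\in C^4_1$, Green's formula gives $\tau_1\int\zeta=C\e^{-2}+O(\e)$ for a constant $C$. Letting $\e\to0$ we get $C=0$ and $\tau_1=0$.

If $k\geq3$ and $\tau_2=0$, then $P_gu_2=96e^{4u_0}$ and $P_gu_3=384e^{4u_0}u_1+\tau_3\zeta$. Hence
$$\tau_3\zeta=P_gu_3-4(u_1P_gu_2-u_2P_gu_1).$$
Since $w_j\in C^4_{7-2j}$, Green's formula gives $\tau_3\int\zeta=C'\e^{-6}+O(\e)$, and so $\tau_3=0$.
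\end{proof}

We end this section with two facts on the positivity of $P_g$.

\begin{lem}\label{conv}
If $g_j\to g$ in $C^1$ and $g_j$ is bounded in $C^2$, then the forms $\langle P_{g_j}\cdot,\cdot\rangle$ converge in norm on $H^2(M)$ to $\langle P_g\cdot,\cdot\rangle$. In particular, if $P_g$ is positive, so is $P_{g_j}$ for large $j$.
\end{lem}
\begin{proof}
The coefficients of $\D_{g_j}$ converge uniformly, and $Ric_{g_j}\to Ric_g$ weakly-$*$ in $L^\infty$. For $u,v$ in the unit ball of $H^2$, the tensors $du\otimes dv$ form a precompact subset of $L^1$. This gives the first claim. A positive $P_g$ is coercive on $H^2/\R$, which gives the second.
\end{proof}

\begin{lem}\label{block}
There is a closed connected four-manifold with positive Paneitz operator and $\kappa=24\pi^2$.
\end{lem}
\begin{proof}
Let $\Sigma_1$ have genus $4$ and curvature $-2$. Let $\Sigma_2$ be the Bolza surface, which has genus $2$, curvature $-1$, and first non-zero eigenvalue larger than $3.8$ \cite{je,su}. On $\Sigma_1\times\Sigma_2$ we have $R=-6$ and $|Ric|^2=10$, so $Q=1$. The volume is $6\pi\cdot4\pi$. Moreover $P=\D^2+2\D_{\Sigma_2}$. Its eigenvalues are $(\lambda+\mu)^2-2\mu$, where $\lambda$ and $\mu$ are eigenvalues of $-\D_{\Sigma_1}$ and $-\D_{\Sigma_2}$. They are positive unless $\lambda=\mu=0$.
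\end{proof}

\section{An expansion of the $Q$-curvature around the standard bubble}\label{s3}

In this section we fix $k\geq2$. We identify the obstructions to raising the order of a formal solution to $k$, and we determine how they respond to a perturbation of the Euclidean metric.

\subsection{The obstructions}

On $\R^4\setminus\{0\}$ put
$$t=\log\rho,\qquad\theta=\frac x\rho,\qquad z=se^{-2t},\qquad T=\frac{1-z}{1+z},\qquad S=\frac{4z}{(1+z)^2}.$$
In this section primes denote $t$-derivatives, so $(z^j)'=-2jz^j$ and $T'=S=1-T^2$. The metric $\gamma=4s(s+\rho^2)^{-2}g_e=S(dt^2+g_{\Sp^3})$ is that of the unit sphere. Since $P_\gamma=\D_\gamma^2-2\D_\gamma$, we have
\begin{equation}\label{fact}
S\D_\gamma=\partial_t^2-2T\partial_t+\D_{\Sp^3},\qquad\cL\psi\,dx=(\D_\gamma+4)(\D_\gamma-6)\psi\,dV_\gamma.
\end{equation}

Let $Y$ be a spherical harmonic of even degree $\ell=2i$, and let $\lambda=\ell+1$. The function
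$$\Xi_\ell=z^i(1+z)\big(3T^2+3\lambda T+\lambda^2-1\big)$$
satisfies, by direct substitution, $\D_\gamma(\Xi_\ell Y)=-4\Xi_\ell Y$ and
\begin{equation}\label{hess}
S\big(\Xi_\ell''+T\Xi_\ell'+S\Xi_\ell\big)=4(\lambda^2-1)(\lambda^2-4)\frac{z^{i+1}}{1+z}.
\end{equation}
Note that $\Xi_0=6T$. Next, the equation $\D_\gamma(\Psi Y)=6\Psi Y$ reads $\Psi''-2(T\Psi)'-\ell(\ell+2)\Psi=4S\Psi$. By Frobenius' method it has a solution
$$\Psi_\ell=(1+z)^2\sum_{j\geq i}F_jz^j,\qquad F_i=1,$$
convergent for $|z|<1$. With $F_j=0$ for $j<i$, the coefficients satisfy
\begin{equation}\label{rec}
\big(j(j+1)-i(i+1)\big)F_j+\big(2j^2-2i(i+1)-4\big)F_{j-1}+\big(j(j-1)-i(i+1)\big)F_{j-2}=0.
\end{equation}

Let $\cK$ be the finite-dimensional space spanned by the series $\Xi_\ell Y$ and $\Psi_\ell Y$, with $\ell\leq2k$ even, modulo $s^{k+1}$. Its elements solve $\cL\psi=0$. For $f\in\cY^k_{2k+1}$ supported in $B$, or for a series $f$ with compact support in $\R^4\setminus\{0\}$, we define the \emph{moment} $\fm(f)\in\cK^*$ by
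$$\fm(f)(\psi)=\int_{\R^4}[s^k](\psi f)\,dx.$$
The integrand is $O(\rho^{-3})$, so the integral converges.

\begin{lem}\label{improve}
Let $w\in\cX^k_{2k-1}$ be supported in $B$. If $\cL w\in\cY^k_{2k+1}$ and $\fm(\cL w)=0$, then $w\in\cX^k_{2k+1}+\R s^k$.
\end{lem}
\begin{proof}
Let $\hat\Xi_\ell$ be the multiple of $\Xi_\ell$ with leading term $z^i$. Then $S\D_\gamma\big((\Psi_\ell-\hat\Xi_\ell)Y\big)=40z^{i+1}Y+\cdots$, so $\Psi_\ell-\hat\Xi_\ell$ begins with a non-zero multiple of $z^{i+1}$. Hence, for even $d\leq2k$ and $Y$ of degree $d$ or $d-2$, the term $s^{d/2}\rho^{-d}Y$ is the leading term of an element of $\cK$.

If $v\in\cX^k_{2k+1}$ is supported in $B$, then $\fm(\cL v)=0$, because integration by parts on $\{\rho>\e\}$ leaves boundary terms of size $O(\e)$. Suppose now that $w_{j'}\in C^4_{2k+1-2j'}$ for all $j'<j$. After subtracting these terms from $w$, we may assume that they vanish. Put $d=2k-2j$. Then $\D^2w_j=[s^j]\cL w$ lies in $C^0_{d-5}\cap C^0_{d-3}$. By the first paragraph, it satisfies the orthogonality conditions of Lemma \ref{weight}. So $w_j\in C^4_{d+1}$, up to a constant when $j=k$. We conclude by induction on $j$.
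\end{proof}

\subsection{The effect of a perturbation of the metric}

For a smooth field $h$ of symmetric endomorphisms with compact support in $\R^4\setminus\{0\}$, put
$$\cE(h)=P_{g_ee^h}\big(-\log(s+\rho^2)\big)+Q_{g_ee^h}-V,\qquad\cE(\e h)=\e\,\cE_1(h)+\e^2\cE_2(h)+O(\e^3).$$
We call any such $h$ a \emph{linear profile}, with \emph{source} $\cE_1(h)$.

For even $j\geq2$, let $H_j$ be the restriction to $\Sp^3\subset\mathbb C^2$ of
$$\mathrm{Re}\big[\xi_1^{j-2}(\xi_1d\xi_2-\xi_2d\xi_1)^2\big],$$
normalized in $L^2(\Sp^3)$. The ambient tensor is even, tangential, trace-free and divergence-free, and its coefficients are harmonic polynomials of degree $j$. Hence (see \cite{ro}) $H_j$ is trace-free and divergence-free on $\Sp^3$, and
$$(\nabla^*\nabla+2)H_j=\nu H_j,\qquad\nu=j(j+2)\in\{8,24,48,80,\dots\}.$$
Moreover $|H_j|^2$ is a constant multiple of $|\xi_1|^{2j-4}$. A \emph{quadratic profile} is a field $h=f(t)H$, where $f\in C^\infty_c(\R)$ and $H$ is the image of some $H_j$ under a rotation, viewed as a tangential endomorphism. Its \emph{source} is $\cE_2(h)$.

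\begin{lem}\label{expand}
Fix $s>0$, and let $\psi$ be smooth near the support of $h$.
\begin{itemize}
\item[(a)] The integral $\int\psi\,\cE_1(h)\,dx$ equals $0$ if $\D_\gamma\psi=6\psi$. It equals $\frac53\int\langle\nabla^2_\gamma\psi+\psi\gamma,h\rangle dV_\gamma$ if $\D_\gamma\psi=-4\psi$.
\item[(b)] For a quadratic profile, $\cE_1(h)=0$. If $\D_\gamma\psi=6\psi$, then
\begin{equation}\label{quad1}
\int\psi\,\cE_2(h)\,dx=-\frac18\iint\psi\,(f''-2Tf'-\nu f)^2|H|^2dt\,d\theta.
\end{equation}
If $\psi$ is any radial function, then
\begin{equation}\label{quad2}
\int\psi\,\cE_2(h)\,dx=\int(\psi\,q-T\psi'\,b)\,dt,
\end{equation}
where $b=\frac13f'^2-\frac16\nu f^2$ and $q=\frac1{24}(f'^2+\nu f^2)''-\frac12f'^2-\frac18(f''-\nu f)^2$.
\end{itemize}
\end{lem}
\begin{proof}
Let $Q$, $R$, $E$ and $\D$ be the $Q$-curvature, scalar curvature, trace-free Ricci tensor and Laplacian of $\gamma e^{\e h}$. By conformal covariance and the definition of $Q$,
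\begin{equation}\label{QR}
\cE(\e h)\,dx=(Q-6)\,dV_\gamma,\qquad6(Q-6)=(6-\D)(R-12)+\tfrac14(R-12)^2-3|E|^2.
\end{equation}
The adjoint of the linearized scalar curvature at $\gamma$ is $\psi\mapsto\nabla^2_\gamma\psi-(\D_\gamma\psi+3\psi)\gamma$. This gives (a).

For (b), write $\gamma e^{\e h}=S\bar g$, where $\bar g=dt^2+g_t$ and $g_t=g_{\Sp^3}e^{\e fH}$. All slices have volume form $d\theta$, and their shape operator is $\frac\e2f'H$. The Ricci endomorphism of $g_t$ is $2+\frac\e2\nu fH+O(\e^2)$. Hence $R_{g_t}=6+O(\e^2)$, and the first variation formula for the total scalar curvature gives
$$\int_{\Sp^3}(R_{g_t}-6)\,d\theta=-\tfrac14\e^2\nu f^2+O(\e^3).$$
By the Gauss, Codazzi and Riccati equations, $R_{\bar g}=R_{g_t}-\frac14\e^2f'^2|H|^2$, and the Ricci endomorphism of $\bar g$ differs from that of the cylinder by $-\frac\e2(f''-\nu f)H+O(\e^2)$. After the conformal change by $S$ we obtain
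$$R=12+S^{-1}(R_{\bar g}-6),\qquad E=-\tfrac\e2(f''-2Tf'-\nu f)H+O(\e^2),$$
where the index of $H$ is lowered with $g_{\Sp^3}$. Inserting this in \eqref{QR} gives $\cE_1(h)=0$ and \eqref{quad1}. For radial $\psi$ it gives
$$\int\psi\,\cE_2(h)\,dx=-\frac1{24}\int(6S\psi-\psi''+2T\psi')(f'^2+\nu f^2)\,dt-\frac18\int\psi\,(f''-2Tf'-\nu f)^2dt.$$
Expanding the square, using $2f'(f''-\nu f)=(f'^2-\nu f^2)'$ and integrating by parts, we get \eqref{quad2}.
\end{proof}

We shall need the following non-vanishing statement.

\begin{lem}\label{arith}
If $k\geq2$ and $k\neq3$, then $D_k:=[z^k](\Psi_0''+2T\Psi_0')\neq0$.
\end{lem}
\begin{proof}
The equation for $\Psi_0$ gives $\Psi_0''+2T\Psi_0'=4(T\Psi_0)'+2S\Psi_0$, so $D_k=8\big(F_{k-1}-k(F_k-F_{k-2})\big)$. Write $F_j=(-1)^jn_j/(j!(j+1)!)$. By \eqref{rec} with $i=0$, the $n_j$ are the integers defined by
$$n_0=1,\qquad n_1=-2,\qquad n_j=(2j^2-4)n_{j-1}-j^2(j-1)^2n_{j-2}.$$
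Eliminating $F_k$ by \eqref{rec}, we find
$$D_k=\frac{8(-1)^{k-1}d_k}{(k-2)!\,(k+1)!},\qquad d_k=(2k+3)n_{k-1}-2k^3n_{k-2}.$$
Modulo $7$ we have
$$(n_0,\dots,n_7)\equiv(1,5,2,2,6,1,2,6),\qquad(d_2,\dots,d_8)\equiv(5,0,4,5,6,6,5).$$
Let $r$ be a positive multiple of $7$. The recurrence gives $n_{r+j}\equiv n_rn_j\pmod7$ for $j\geq0$. Hence $7\nmid n_r$, and $d_{r+j}\equiv n_rd_j\pmod7$ for $j\geq2$. This leaves only the case $k=r+3$. Here we compute modulo $r^2$:
$$n_{r+1}\equiv(-2+4r)n_r,\qquad n_{r+2}\equiv(4+8r)n_{r+1}-(4+12r)n_r\equiv(-12-12r)n_r,$$
$$d_{r+3}\equiv(9+2r)n_{r+2}-54(1+r)n_{r+1}\equiv-240\,r\,n_r.$$
Thus $d_{r+3}/r$ is an integer congruent to $-240n_r\not\equiv0$ modulo $7$.
\end{proof}

Since $\Psi_0=1+3z+2z^2-\frac13z^3+\cdots$, the function $\psi^*=6\Psi_0-T$ has constant term $5$ and no $z^3$ term. The next proposition is the main point of the construction.

\begin{pro}\label{cone}
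There are finitely many profiles $h_i$, with disjoint supports and sources $f_i$, such that $\{\sum y_i\,\fm(f_i):y_i>0\}$ is a linear subspace of $\cK^*$. This subspace is all of $\cK^*$ if $k\neq3$. It contains the annihilator of $\psi^*$ if $k=3$.
\end{pro}
\begin{proof}
Let $\mathcal C\subset\cK^*$ be the convex cone generated by the moments of all sources, and let $\mathcal D\subset\cK$ be its dual cone. Both are invariant under $SO(4)$. Moments are computed by taking the coefficient of $s^k$ in Lemma \ref{expand}.

We shall use the functions $f=e^{kt}\cos(\vartheta t)\varrho(t/R)$, where $\vartheta\geq0$, $0\not\equiv\varrho\in C^\infty_c(\R)$ and $R\to\infty$. Put $\omega=k+\sqrt{-1}\,\vartheta$. For real polynomials $p_1,p_2$ we have
\begin{equation}\label{symbol}
\int e^{-2kt}\,p_1(\partial_t)f\;p_2(\partial_t)f\,dt\Big/\int e^{-2kt}f^2dt\longrightarrow\mathrm{Re}\big(p_1(\omega)\overline{p_2(\omega)}\big).
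\end{equation}

\emph{Step 1: radial elements of $\mathcal D$.} Let $\psi=c_1T+c_2\Psi_0\in\mathcal D$. Put $\alpha_0=[z^k]\psi$ and $\alpha_1=[z^k](T\psi')$. By \eqref{quad2} and \eqref{symbol}, $\alpha_0\hat q-\alpha_1\hat b\geq0$ for all $\vartheta$ and $\nu$, where
$$\hat b=\tfrac16(2|\omega|^2-\nu),\qquad\hat q=\tfrac{k^2}6(|\omega|^2+\nu)-\tfrac12|\omega|^2-\tfrac18|\omega^2-\nu|^2.$$
Letting $\vartheta\to\infty$ gives $\alpha_0\leq0$. For $\vartheta=0$ and $\nu=\mu k^2$ we have
$$\hat b=\frac{k^2}6(2-\mu),\qquad\hat q=k^4\Big(\frac{1+\mu}6-\frac{(\mu-1)^2}8-\frac1{2k^2}\Big).$$
There are eigenvalues $\nu_-\leq2k^2\leq\nu_+$ for both of which $\hat q>0$. For $k=2,3,4$ take $(\nu_-,\nu_+)=(8,8)$, $(8,24)$, $(24,48)$. For $k\geq5$ take two consecutive eigenvalues. Their ratio is at most $\frac53$, so $\frac65\leq\mu\leq\frac{10}3$ and $\hat q\geq k^4(\frac1{24}-\frac1{2k^2})>0$. A convex combination of the two pairs $(\hat b,\hat q)$ has $\hat b=0$ and $\hat q>0$. Hence $\alpha_0=0$. Since $\hat b$ takes both signs as $\vartheta$ and $\nu$ vary, also $\alpha_1=0$.

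By \eqref{quad2}, $\psi$ annihilates the moments of all quadratic sources. It annihilates those of linear sources too, since these form a vector space. If $k=3$, then $\alpha_0=0$ means that $\psi\in\R\psi^*$. If $k\neq3$, we use $T''+2TT'=0$ to get $c_2D_k=4k^2\alpha_0+2\alpha_1=0$. Lemma \ref{arith} gives $c_2=0$, and then $c_1=0$ because $[z^k]T\neq0$.

\emph{Step 2: $\mathcal D$ is the annihilator of $\mathcal C$.} Let $\psi\in\mathcal D$ and $\mathfrak c\in\mathcal C$. The continuous function $O\mapsto\mathfrak c(\psi\circ O)$ on $SO(4)$ is non-negative. Its mean is zero, by Step 1 applied to the average of $\psi$. Hence $\mathfrak c(\psi)=0$. In particular, $\mathcal D$ is an invariant linear subspace.

\emph{Step 3: $\mathcal D$ consists of radial elements.} The spaces of spherical harmonics are absolutely irreducible and pairwise inequivalent. So it suffices to consider a series $c_1\Xi_\ell+c_2\Psi_\ell$, with $2\leq\ell=2i\leq2k$, whose product with every $Y$ of degree $\ell$ lies in $\mathcal D$, and to show that it is zero modulo $z^{k+1}$.

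If $i<k$, apply Lemma \ref{expand}(a) to $h=\varphi\,\partial_t\otimes dt$ with $\varphi$ arbitrary. This gives $c_1[z^k]\big(S(\Xi_\ell''+T\Xi_\ell'+S\Xi_\ell)\big)=0$, so $c_1=0$ by \eqref{hess}. If $i=k$, then $\Xi_\ell$ and $\Psi_\ell$ are proportional modulo $z^{k+1}$, and we may take $c_1=0$.

Suppose $c_2\neq0$. Let $Y$ be the Legendre polynomial of degree $i$ evaluated at $|\xi_1|^2-|\xi_2|^2$. This is a spherical harmonic of degree $\ell$, equal to $1$ on the circle $|\xi_1|=1$. As $|H_j|^2$ concentrates on this circle, we can fix $j$ with $\int Y|H_j|^2d\theta\neq0$. Put $b_n=[z^k](T^n\Psi_\ell)$ for $n=0,1,2$. By Step 2, \eqref{quad1} and \eqref{symbol},
$$b_0|\omega^2-\nu|^2-4kb_1(|\omega|^2-\nu)+4b_2|\omega|^2=0\quad\text{for all }\vartheta.$$
Hence $b_0=b_1=b_2=0$. But $b_0=F_k+2F_{k-1}+F_{k-2}$, $b_1=F_k-F_{k-2}$ and $b_2=F_k-2F_{k-1}+F_{k-2}$, so $F_k=F_{k-1}=0$. The last coefficient in \eqref{rec} is non-zero for indices at least $i+2$. Running the recurrence downwards gives $F_i=0$, a contradiction.

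\emph{Step 4.} We have shown that $\mathcal D=\{0\}$ if $k\neq3$, and that $\mathcal D$ is a subspace of $\R\psi^*$ if $k=3$. By duality, the convex set $\mathcal C$ is dense in the annihilator of $\mathcal D$, hence equal to it. Choose finitely many sources whose moments generate, as a cone, a basis of $\mathcal C$ and its negative. Their combinations with strictly positive coefficients then fill $\mathcal C$. Finally,
\begin{equation}\label{scale}
\cE\big(h(\cdot/r)\big)(s,x)=r^{-4}\cE(h)(s/r^2,x/r),
\end{equation}
so dilating a profile multiplies its moment by $r^{-2k}>0$. We can therefore make the supports disjoint.
\end{proof}

\section{A regular formal solution of order one}\label{s4}

In this section we construct the manifold $M$ and the starting point of the induction.

\begin{pro}\label{base}
Let $N$ and $m$ be as in Theorem \ref{t1}. A connected sum $M$ of at least $22m$ copies of $N$ admits a group action as in Section \ref{s2} and a regular formal solution of order $1$ with defect $0$.
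\end{pro}
\begin{proof}
Let $g$ be admissible, and let $\mu$ be a finite signed measure supported away from $\cO$. There are a unique $\tau\in\R$ and a function $G$, unique up to a constant, such that
\begin{equation}\label{green}
(P_gG+Q_g-\tau\zeta)\,dV_g=16\pi^2\sum_{p\in\cO}\delta_p+\mu.
\end{equation}
Near $a$, the function $G+2\log\rho$ is biharmonic and even. We put
$$\Theta(g,\mu)=\big(\tau,\ \nabla^2(G+2\log\rho)(a)\big)\in\R^{11}.$$
This is affine in $\mu$. It is unaffected by conformal changes of $g$ supported away from $\cO\cup\mathrm{supp}\,\zeta$. We shall find an $11$-parameter family of metrics on which $\Theta(\cdot,0)$ has a non-degenerate zero.

\emph{Step 1: a balanced configuration on the sphere.} Let $\Gamma$ be the group of order $2m$ acting on $\Sp^4\subset\mathbb C\times\R^3$ which is generated by $(\xi,v)\mapsto(\bar\xi,-v)$ and by the rotation of $\xi$ through the angle $2\pi/m$. Let $a=(1,0)$, with stereographic coordinates $x$. Let $g_0$ be conformal to the round metric and Euclidean near $a$. It is admissible.

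For $p\notin\cO$, put $Z(p)=\Theta(g_0,\sum_{O\in\Gamma}\delta_{Op})-\Theta(g_0,0)$. Then $Z$ is continuous, and the linear part of $\Theta(g_0,\cdot)$ is $\frac1{2m}\int Z\,d\mu$. This linear part is onto. Indeed, for a quadratic form $q$, it sends $(P_{g_0}(\chi q)-\tau\zeta)dV_{g_0}$ to $(\tau,\nabla^2q)$. Hence there are points $p_1,\dots,p_{11}$ with trivial stabilizers such that the $Z(p_i)$ form a basis. Changing $\zeta$ only composes $\Theta(g_0,\cdot)$ with a linear isomorphism. So we may assume that no $p_i$ lies in $\mathrm{supp}\,\zeta$ or, after shrinking $B$, in a translate of $\overline B$.

Take small balls $B_i\ni p_i$ whose translates are all disjoint, and make $g_0$ Euclidean on them by a conformal change. In Euclidean coordinates $x$ on $B_i$, choose $A_i\in C^\infty_c(B_i)$ with $\frac12\int A_i^2dx=1$. Let $\mu_i$ be the invariant extension of $\frac12A_i^2dx$, and put $\mu_y=\sum y_i\mu_i$. Choose $n$ points in each $B_i\setminus\mathrm{supp}\,A_i$, and let $\Pi$ be the union of their orbits. It has $22mn$ points. Let $\alpha=\kappa_{g_N}-16\pi^2>0$. In the basis $Z(p_i)$,
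\begin{equation}\label{affine}
\Theta\Big(g_0,\ \mu_y-\alpha\sum_{p\in\Pi}\delta_p\Big)=\Theta(g_0,0)+J_1y-\alpha nJ_2(1,\dots,1).
\end{equation}
If the $B_i$ are small, the matrices $J_1$ and $J_2$ are as close to the identity as we wish, uniformly in $n$. We fix $n$ so large that the zero of this invertible affine map lies in $(0,\infty)^{11}$.

\emph{Step 2: replacing the point masses by copies of $N$.} Cut off the non-Euclidean part of $g_N$ in small normal balls about a point $p_N$. The resulting metrics converge to $g_N$ in $C^1$ and are bounded in $C^2$, and their total $Q$-curvatures $\frac16\int(R^2-3|Ric|^2)$ converge to $\kappa_{g_N}$. By Lemma \ref{conv}, we may thus assume from the start that $g_N$ is flat near $p_N$.

By conformal changes near the punctures, give $\Sp^4\setminus\Pi$ and $N\setminus\{p_N\}$ ends isometric to $[0,\infty)\times\Sp^3$. Cut all ends at length $L$, and attach equivariantly one copy of $N$ at each point of $\Pi$. This gives $M$, an action of $\Gamma$, and a metric $g_L$. We claim that for large $L$ and all functions $u$, invariant or not,
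\begin{equation}\label{coer}
\langle P_{g_L}u,u\rangle\geq c\,\|du\|^2_{H^1(g_L)},\qquad c>0\text{ independent of }L.
\end{equation}
The corresponding inequality holds on the closed manifolds $\Sp^4$ and $N$ by positivity. The left side is conformally invariant. So Hardy's inequality for $du$ shows that it also holds for the metrics with cylindrical ends, if $u$ is constant near each puncture. Now let $u$ be a function on $M$. Each neck contains a unit segment carrying at most a fraction $C/L$ of $\|du\|^2_{H^1}$. By Poincar\'e's inequality, we can make $u$ constant near the middle of each such segment by adding a function $v$ with $\|dv\|^2_{H^1}\leq CL^{-1}\|du\|^2_{H^1}$. We apply the inequalities on the pieces to $u+v$. The form $\langle P_{g_L}\cdot,\cdot\rangle$ is bounded in this seminorm uniformly in $L$, so \eqref{coer} follows. In particular $g_L$ is admissible.

Next we show that $\Theta(g_L,\mu_y)$ converges to \eqref{affine} as $L\to\infty$. Let $G_0$ solve \eqref{green} on $\Sp^4$ for the measure in \eqref{affine}, and let $G_N$ solve $P_{g_N}G_N+Q_{g_N}=\kappa_{g_N}\delta_{p_N}$. Let $\xi$ and $\xi'$ be flat coordinates at $p\in\Pi$ and at $p_N$. After passing to the cylindrical metrics, these two functions become
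$$\Big(1+\frac\alpha{8\pi^2}\Big)\log|\xi|+\text{smooth},\qquad-\Big(1+\frac\alpha{8\pi^2}\Big)\log|\xi'|+\text{smooth}.$$
Since $|\xi||\xi'|$ is constant on the neck, the slopes agree. We add a suitable constant to each copy of $G_N$ and patch in the middle of the necks. This solves \eqref{green} on $M$, with $\mu=\mu_y$, up to an error $O(e^{-L})$ supported in unit segments. By \eqref{coer} and Poincar\'e's inequality along the necks, the error is removed by changing $\tau$ by $O(e^{-L})$ and $G$ by a function $v$ with $\|dv\|_{H^1}=O(Le^{-L})$. As $v$ is biharmonic near $a$, the convergence follows. We fix $L$ so large that $y\mapsto\Theta(g_L,\mu_y)$ is invertible, with its zero in $(0,\infty)^{11}$.

\emph{Step 3: replacing $\mu_y$ by oscillations.} For $y\in(0,\infty)^{11}$ and $j\in\N^*$, we modify $g_L$ on the support of $A_i$ and its translates by setting
$$g_{y,j}=dx_1^2+dx_2^2+e^{2\varphi}dx_3^2+e^{-2\varphi}dx_4^2,\qquad\varphi=\sqrt{y_i}\,j^{-2}A_i(x)\cos(jx_1).$$
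The volume form is unchanged, and Lemma \ref{conv} applies as $j\to\infty$. On the modified region,
$$Ric=\sqrt{y_i}\,A_i\cos(jx_1)(dx_3^2-dx_4^2)+O(1/j),\qquad R=O(1/j).$$
Hence $\D R\to0$ in $H^{-2}$ there, and $|Ric|^2\rightharpoonup y_iA_i^2$ weakly in $L^2$. It follows that
$$Q_{g_{y,j}}dV\to Q_{g_L}dV-\mu_y\quad\text{in }H^{-2}.$$
By the same arguments, this convergence and that of the Paneitz forms hold together with the first derivatives in $y$, locally uniformly in $y$. Solving \eqref{green} for $G-U_0\in H^2/\R$ and $\tau$, we get $\Theta(g_{y,j},0)\to\Theta(g_L,\mu_y)$ in $C^1_{loc}$. We fix $j$ large. Then $y\mapsto\Theta(g_{y,j},0)$ has a zero $y^0$ with invertible derivative, and $g=g_{y^0,j}$ is admissible.

\emph{Step 4: conclusion.} Let $G$ correspond to $(g,0)$, and let $w_0=G-U_0$, normalized by $w_0(a)=0$. It is smooth and even, and its Hessian vanishes at $a$. So $w_0\in C^4_3$. The function $P_g(\chi\rho^{-2})$ on $M^*$ vanishes near $\cO$ and has integral zero, because $\D\rho^{-2}=0$. Hence it equals $P_gw_1$ for a smooth $w_1$ with $w_1(a)=0$. Then $(g,w_0+sw_1)$ is a formal solution of order $1$ with defect $0$.

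To prove regularity, let $\mathcal H$ be spanned by the $\partial_{y_i}g_{y,j}$ at $y^0$, and let $f_0+sf_1\in\cY^1_3$. By Lemma \ref{weight} and a cut-off, we may assume that $f_0$ and $f_1$ vanish near $\cO$. Choose $\dot y$ so that $\Theta(g_{y^0+\e\dot y,j},\e f_0dV_g)$ has zero derivative at $\e=0$. Differentiating \eqref{green} gives $h\in\mathcal H$ and $v_0\in C^4_3$ which solve the linearized equation at order $s^0$. At order $s^1$ it remains to solve $P_gv_1-\sigma_1\zeta=\tilde f_1$, with $\tilde f_1$ vanishing near $\cO$. This is possible for one value of $\sigma_1$, and the normalization $v_1(a)=0$ gives $v_1\in C^4_1$.
\end{proof}

\section{Refinement of formal solutions}\label{s5}

In this section we raise the order of a formal solution by a small change of the metric. We use the following consequence of Graves' theorem \cite{gr}. Let $\mathcal F_0$ be a $C^1$ map between Banach spaces, with a zero at which its derivative is onto. If $\mathcal F_r\to\mathcal F_0$ in $C^1$ on a neighborhood of this zero, then the $\mathcal F_r$ have zeros converging to it, at which their derivatives are onto.

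\begin{pro}\label{step}
Let $k\geq2$ and $c\in\R$, with $c=0$ if $k=3$. Let $(g,w)$ be a regular formal solution of order $k-1$ with defect $0$. Then there are regular formal solutions $(g',w')$ of order $k$ with defect $c$, with $g'$ arbitrarily close to $g$ in $C^{k-1}$. Moreover, their truncations modulo $s^k$ are regular formal solutions of order $k-1$ with defect $0$.
\end{pro}
\begin{proof}
By \eqref{onto}, we can add a term $s^kw_k$ to $w$ so that $w\in\cX^k_{2k-1}$ and $\cN(g,w)=cs^k\zeta$ modulo $s^{k+1}$. By \eqref{onto} and regularity, the map
\begin{equation}\label{surj}
\mathcal H\times\cX^k_{2k-1}\times\mathcal T\to\cY^k_{2k-1},\qquad(h,v,\sigma)\mapsto D\cN(g,w)(h,v)-\sigma\zeta
\end{equation}
is onto. Let $\eta$ be a cut-off function, equal to $1$ near $a$ and supported in a ball on which $g=g_e$, $\chi=1$ and all elements of $\mathcal H$ vanish. For admissible $\tilde g$ and $\tilde w\in\cX^k_{2k-1}$ put
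$$\Phi(\tilde g,\tilde w)=\cL(\eta\tilde w)-\eta\,\cN(\tilde g,\tilde w).$$
By \eqref{local}, this equals $V(e^{4\tilde w}-1-4\tilde w)$ near $a$. Hence $\Phi$ is smooth with values in $\cY^k_{4k-2}\subset\cY^k_{2k+1}$, and its moment is defined.

\emph{Step 1: the limit problem.} With $h_i$ and $f_i$ as in Proposition \ref{cone}, define
$$\mathcal F_0(h,\tilde w,\sigma,y)=\Big(\cN(g+h,\tilde w)-(cs^k+\sigma)\zeta,\ \ \fm\big(\Phi(g+h,\tilde w)\big)-\sum y_i\,\fm(f_i)\Big)\in\cY^k_{2k-1}\times\cK^*$$
for small $h\in\mathcal H$, $\tilde w\in\cX^k_{2k-1}$, $\sigma\in\mathcal T$ and $y_i>0$. If $k\neq3$, then \eqref{surj} and Proposition \ref{cone} show that $\mathcal F_0$ has a zero $(0,w,0,y)$ at which its derivative is onto.

If $k=3$, let $v_*$ solve $P_gv_*=\zeta$ on $M^*$, with $v_*=b\log\rho+\text{smooth}$ near $a$. Here $b\neq0$, because $\int\zeta\neq0$. Adding $\sigma_3s^3(v_*,1)$ to $(\tilde w,\sigma)$ at $h=0$ does not change the first component of $\mathcal F_0$. It changes the second one by $\sigma_3\,\fm(s^3\D^2(\eta v_*))$. This moment does not annihilate $\psi^*$, since $b\neq0$ and $\psi^*$ has non-zero constant term. The map \eqref{surj} remains onto after this change, by \eqref{onto}. So again $\mathcal F_0$ has a zero with $h=0$ at which its derivative is onto.

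\emph{Step 2: inserting the profiles.} For small $r>0$ put
$$h_{r,y}=\sum_{h_i\text{ linear}}y_i\,r^{2k}h_i(\cdot/r)+\sum_{h_i\text{ quadratic}}\sqrt{y_i}\,r^kh_i(\cdot/r),\qquad g_{r,h,y}=(g+h)e^{h_{r,y}}.$$
The field $h_{r,y}$ is supported in an annulus $r/C\leq\rho\leq Cr$, on which $\eta=1$. We have
$$\cN(g_{r,h,y},\tilde w)-\cN(g+h,\tilde w)=\cE(h_{r,y})+\big(P_{g_ee^{h_{r,y}}}-\D^2\big)\tilde w=\sum y_if_{i,r}+\mathcal R_r,$$
where $f_{i,r}(s,x)=r^{2k-4}f_i(s/r^2,x/r)$. The $f_{i,r}$ are bounded in $\cY^k_{2k}$, and $\fm(f_{i,r})=\fm(f_i)$. By \eqref{scale}, the disjointness of the supports and Lemma \ref{expand}(b), the higher Taylor terms of $\cE$ contribute $O(r^k)$ to the $\cY^k_{2k}$ norm of $\mathcal R_r$. The term containing $\tilde w$ contributes $O(r^k\cdot r^{2k-1}\cdot r^{-2k})=O(r^{k-1})$. The same bounds hold for the derivatives in $(\tilde w,y)$, uniformly for $\tilde w$ bounded and $y$ in a compact set. For $f$ supported in the annulus, we have $\|f\|_{\cY^k_{2k-1}}\leq Cr\|f\|_{\cY^k_{2k}}$ and $|\fm(f)|\leq C\|f\|_{\cY^k_{2k}}$. Therefore
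$$\mathcal F_r(h,\tilde w,\sigma,y)=\Big(\cN(g_{r,h,y},\tilde w)-(cs^k+\sigma)\zeta,\ \ \fm\big(\Phi(g_{r,h,y},\tilde w)\big)\Big)$$
converges to $\mathcal F_0$ in $C^1$ near the zero found in Step 1. So, for small $r$, it has a nearby zero $(h,w',\sigma,y)$ at which its derivative is onto. Put $g'=g_{r,h,y}$. As $r\to0$, the metric $g'$ converges to $g$ in $C^{k-1}$ and is bounded in $C^k$. By Lemma \ref{conv} it is admissible.

\emph{Step 3: conclusion.} Since $\eta\zeta=0$, we have $\cL(\eta w')=\Phi(g',w')$. This lies in $\cY^k_{2k+1}$ and has zero moment. By Lemma \ref{improve}, after subtracting a constant multiple of $s^k$, we have $w'\in\cX^k_{2k+1}$. Lemma \ref{ident} then gives $\sigma=0$. So $(g',w')$ is a formal solution of order $k$ with defect $c$.

Let $\mathcal H'$ be the space of variations of $g_{r,h,y}$ with respect to $(h,y)$. Given $f\in\cY^k_{2k+1}$, choose a preimage of $(f,-\fm(\eta f))$ under $D\mathcal F_r$, and let $v\in\cX^k_{2k-1}$ be its $\tilde w$-component. The corresponding variation of $\Phi$ is $\cL(\eta v)-\eta f$. It lies in $\cY^k_{2k+1}$ and has moment $-\fm(\eta f)$. Lemma \ref{improve} gives $v\in\cX^k_{2k+1}+\R s^k$, and the constant can be dropped. Hence $(g',w')$ is regular. Finally, the first component of $D\mathcal F_r$ is onto $\cY^k_{2k-1}$. Reducing modulo $s^k$ gives the regularity of the truncation.
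\end{proof}

\section{One-dimensional parametrization of bubbling solutions}\label{s6}

From now on $s$ is a small positive number. Fix an admissible metric $g_*$ with $\kappa_{g_*}=16\pi^2m$. Let $\cG$ be the set of smooth invariant metrics $g$ such that $\kappa_g=16\pi^2m$, $\|g-g_*\|_{C^6}\leq\e_0$, and $g-g_e$ vanishes to infinite order at $a$. We give $\cG$ the $C^6$ topology. We take $\e_0$ so small that, on $\cG$, the operators $P_g$ are positive and satisfy uniform elliptic estimates. On $B$ we have, uniformly on $\cG$,
\begin{equation}\label{coef}
P_g-\D^2=\sum_{1\leq|I|\leq4}O(\rho^{2+|I|})\,\partial^I.
\end{equation}
We fix $p=16/15$, so that $W^{4,p}$ embeds compactly in $C^0$.

For $g\in\cG$, let $w_g$ solve $P_g(U_0+w_g)+Q_g=16\pi^2\sum_{a'\in\cO}\delta_{a'}$ with $w_g(a)=0$. By \eqref{coef}, $P_gw_g$ is bounded. So $w_g$ is bounded in $C^3$, and $w_g=O(\rho^2)$ by evenness. Put
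$$V_g=96s^2e^{4(U_s+w_g)},\qquad T_s=1-\frac{2s\chi}{s+\rho^2}.$$
On $M^*$ we have $\cN(g,w_g)=P_g(U_s-U_0)-V_g$. The derivatives of order $i\geq1$ of $U_s-U_0$ and of $T_s$ are $O(s\rho^{-2-i})$, and $\cL T_s=0$ near $a$. By \eqref{coef}, both $\cN(g,w_g)$ and $(P_g-4V_g)T_s$ are $O(s+\rho^2V)$ on $B$, and $O(s)$ outside its translates. Hence
\begin{equation}\label{err}
\|V_g\|_{L^p}\leq Cs^{-1/8},\qquad\|\cN(g,w_g)\|_{L^p}\leq Cs^{7/8},\qquad\|(P_g-4V_g)T_s\|_{L^1}\leq Cs.
\end{equation}

\begin{lem}\label{linear}
There is $s_0>0$ such that, for $g\in\cG$, $0<s\leq s_0$ and $f\in L^p(M)$, the problem
$$P_g\phi-4V_g\phi-\tau\zeta=f,\qquad\phi(a)=0$$
has a unique solution $(\phi,\tau)\in W^{4,p}(M)\times\R$. It satisfies $\|\phi\|_{L^\infty}+|\tau|\leq s^{-1/16}\|f\|_{L^p}$.
\end{lem}
\begin{proof}
The problem is Fredholm of index zero, so it suffices to prove the estimate. If it fails, there is a sequence with $s\to0$, $g\in\cG$, $\|\phi\|_{L^\infty}+|\tau|=1$ and $\|f\|_{L^p}\leq s^{1/16}$. Testing the equation with $T_s$ and then with $1$, we get
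\begin{equation}\label{test}
\tau=O(s^{1/16}),\qquad\int_BV_g\phi\,dx=O(s^{1/16}).
\end{equation}
Along a subsequence, $\phi(\sqrt s\,\cdot)$ converges locally uniformly to a bounded even solution of $\D^2\phi_\infty=384(1+\rho^2)^{-4}\phi_\infty$. Seen on $\Sp^4$, its bounded point singularity is removable. By \eqref{fact} it is a first spherical harmonic. Being even, it is a multiple of $(\rho^2-1)/(\rho^2+1)$. As $\phi_\infty(0)=0$, it vanishes. In particular $\sup_B\rho^4V_g|\phi|\to0$.

For $x\in B$ put
$$v(x)=\frac1{2\pi^2}\int_B\log\frac1{|x-y|}\,V_g(y)\phi(y)\,dy,$$
so that $\D^2v=4V_g\phi$ on $B$. By \eqref{test}, replacing the kernel by $\log\frac{\sqrt s+|x|}{|x-y|}$ changes $v$ by $o(1)$. We now rescale, and use the Cauchy-Schwarz inequality, dominated convergence and the bound
$$\sup_{x\in\R^4}\int_{\R^4}\Big(\log\frac{1+|x|}{|x-y|}\Big)^2\frac{dy}{(1+|y|)^8}<\infty.$$
We obtain $\sup_B|v|\to0$. Scaled interior $W^{4,p}$ estimates on dyadic annuli, together with \eqref{coef}, then give $P_g(\chi v)-4V_g\phi\to0$ in $L^p(M)$. Hence $P_g(\phi-\chi v)\to0$ in $L^p(M)$, and the oscillation of $\phi$ tends to zero. Since $\phi(a)=0$ and $\tau\to0$, this is a contradiction.
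\end{proof}

\begin{pro}\label{reduce}
After decreasing $s_0$, for each $g\in\cG$ and $0<s\leq s_0$ there is a unique pair $(\phi,\tau_g(s))\in W^{4,p}(M)\times\R$ with
$$\cN(g,w_g+\phi)=\tau_g(s)\zeta,\qquad\phi(a)=0,\qquad\|\phi\|_{L^\infty}\leq s^{1/2}.$$
The number $\tau_g(s)$ is continuous in $(g,s)$. If $g\in\cG$ is part of a formal solution of order $k$ with defect $c$, then
$$\tau_g(s)=cs^k+o(s^k)\quad\text{as }s\to0.$$
\end{pro}
\begin{proof}
The equation reads
\begin{equation}\label{fixed}
P_g\phi-4V_g\phi-\tau\zeta=-\cN(g,w_g)+V_g(e^{4\phi}-1-4\phi).
\end{equation}
We invert the left side by Lemma \ref{linear}. By \eqref{err}, on the ball of radius $s^{1/2}$ in $C^0(M)$, the resulting map has size $O(s^{13/16})$ and Lipschitz constant $O(s^{5/16})$. It depends continuously on $(g,s)$. The contraction principle gives the first two claims.

Let $(g,w)$ be a formal solution of order $k$ with defect $c$. Its coefficients lie in $C^4_1\subset W^{4,p}(M)$ and vanish at $a$, and $w_0=w_g$. Evaluate the polynomial $w$ at the number $s$, and put $e_s=\cN(g,w)-cs^k\zeta$. Away from $\cO$ we have $e_s=O(s^{k+1})$. Near $a$ we have $e_s=\D^2w-V(e^{4w}-1)$, whose Taylor polynomial of order $k$ in $s$ is zero.

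If $\rho\geq\sqrt s$, then $w$ is a polynomial in $z=s/\rho^2\in[0,1]$ with coefficients $O(\rho^{2k+1})$, and Taylor's formula gives $|e_s|\leq C\rho^{2k-3}z^{k+1}=Cs^{k+1}\rho^{-5}$. If $\rho\leq\sqrt s$, then both terms of $e_s$ are $O(s^k\rho^{-3})$. Hence $\|e_s\|_{L^p}\leq Cs^{k+3/8}$.

Thus $(w-w_0,cs^k)$ solves \eqref{fixed} up to the error $e_s$, and $\|w-w_0\|_{L^\infty}=O(s)$. Subtracting the two equations, and using Lemma \ref{linear} and the Lipschitz bound, we get $|\tau_g(s)-cs^k|\leq Cs^{k+5/16}$.
\end{proof}

By elliptic regularity, the function
\begin{equation}\label{sol}
u_{g,s}=U_s+w_g+\phi+\log(2\sqrt s)
\end{equation}
is a smooth solution of $P_gu+Q_g=6e^{4u}+\tau_g(s)\zeta$.

\section{Proof of the results}\label{s7}

\begin{proof}[Proof of Theorem \ref{t1}]
We start from Proposition \ref{base} and apply Proposition \ref{step} with $c=0$ for $k=2,\dots,7$. This gives a metric $g_7$ carrying a regular formal solution of order $7$ with defect $0$. We define $\cG$, $\e_0$ and $s_0$ with $g_*=g_7$, and put $s_7=s_0$.

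For $k\geq8$ we construct numbers $0<s_k<s_{k-1}/2$ and metrics $g_k\in\cG$, each carrying a regular formal solution of order $k$ with defect $0$, such that
\begin{equation}\label{signs}
\|g_k-g_{k-1}\|_{C^{k-1}}\leq2^{-k}\e_0,\qquad(-1)^j\tau_{g_k}(s_j)>\tfrac12s_j^j\quad\text{for }8\leq j\leq k.
\end{equation}
Given $g_{k-1}$, we first apply Proposition \ref{step} with $c=(-1)^k$, and obtain a metric $g'\in\cG$. By Proposition \ref{reduce}, there is $s_k<s_{k-1}/2$ with $(-1)^k\tau_{g'}(s_k)>\frac12s_k^k$. We then apply Proposition \ref{step} with $c=0$ to the truncation of the formal solution for $g'$, and obtain $g_k$. Both changes can be taken arbitrarily small in $C^{k-1}$. By continuity of $\tau$, we can choose them so that the finitely many strict inequalities already obtained persist. This proves \eqref{signs}.

The metrics $g_k$ converge in $C^\infty$ to a metric $g\in\cG$, which gives (i). By \eqref{signs}, $(-1)^j\tau_g(s_j)>0$ for all $j\geq8$. So $\tau_g$ has a zero $\hat s_l\in(s_{l+1},s_l)$ for each $l\geq8$, and $u_l=u_{g,\hat s_l}$ solves \eqref{main}. By \eqref{sol}, $u_l(a)=\log(2/\sqrt{\hat s_l})\to+\infty$, while $u_l\to-\infty$ locally uniformly on $M^*$. The measures $6e^{4u_l}dV_g$ are invariant and have mass $16\pi^2m$. This gives (ii).

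By \eqref{cgb}, the Euler characteristic of $N$ is at least $3$, so that of $M$ is at least $2+22m$. Hence $M$ is not a sphere, and \eqref{cgb} shows that $W_g\neq0$ at some point of $M^*$. At this point, the norm $e^{-2u_l}|W_g|$ of the Weyl tensor of $e^{2u_l}g$ tends to infinity. This gives (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
That (b) implies (a) is \cite[Corollary 1.3]{mal}. The converse follows from Theorem \ref{t1} and Lemma \ref{block}, since all the metrics $e^{2u_l}g$ have the same volume $8\pi^2m/3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
By Propositions \ref{base} and \ref{step}, there is a formal solution $(g_*,w)$ of order $k$ with prescribed defect $c=\pm1$. We apply Proposition \ref{reduce} to $g_*$. Let $b=16\pi^2m/\int\zeta\,dV_{g_*}$, solve $P_{g_*}\varphi+Q_{g_*}=b\zeta$, and put $g=e^{2\varphi}g_*$. Take any sequence $s_l\to0$, and set
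$$t_l=1-\frac{\tau_{g_*}(s_l)}b,\qquad u_l=u_{g_*,s_l}-\varphi+\frac14\log\frac6{t_l\kappa_g}.$$
By conformal covariance, $u_l$ solves \eqref{teq}. By \eqref{sol}, $\max_Mu_l+\frac12\log s_l$ has a finite limit. Since $t_l-1=-(c/b)s_l^k+o(s_l^k)$, the theorem follows.
\end{proof}

\end{document}
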